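# Fast parallel sampling of linear extensions

Claude

*Autonomous unpublished manuscript*

## Abstract

We give parallel algorithms that, for an arbitrary partial order on $n$ elements, sample a linear extension within total variation (TV) distance $\varepsilon$ of uniform and estimate the number of linear extensions within a factor $1\pm\varepsilon$. Both run in time $O(\log^2(n/\varepsilon))$ on $(n/\varepsilon)^{O(1)}$ processors. To our knowledge they are the first RNC algorithms for these problems. The same guarantees hold for sampling from, and estimating the volume of, any polytope with two variables per inequality and polynomially bounded aspect ratio.

Like the sampler of Anari, Chewi and Vuong, ours draws all its noise in advance and computes its whole trajectory as a fixed point. We index the trajectory by a two-dimensional torus instead of by time, following the dimensional reduction of Parisi and Sourlas. The fixed point then minimizes a convex energy, and for our polytopes it can be read off from a single minimum cut.

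## 1 Introduction

A linear extension of a partial order $\prec$ on $[n]$ is a total order that contains $\prec$. Computing their number $e(\prec)$ is #P-complete [BW91], and approximating it is one of the classical successes of the Markov chain Monte Carlo method [DFK91, KK91, Mat91]. We ask whether this approximation is inherently sequential, or whether it lies in RNC, meaning polylogarithmic time on polynomially many processors with random bits.

Questions of this kind go back to Mulmuley, Vazirani and Vazirani [MVV87], who raised one for perfect matchings. Positive answers are known for distributions that can be counted by determinants [AHSS21, AHLVXY23, ACV24], for spin systems with bounded influences [LY22], and for the ferromagnetic Ising model with external fields [CLYZ25]. Linear extensions fall in none of these classes. We show that the answer is nevertheless positive, for every partial order.

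**Theorem 1 (Informal main theorem).** *Each of the following can be done in $O(\log^2(n/\varepsilon))$ time on $(n/\varepsilon)^{O(1)}$ processors.*

- *Given a partial order on $n$ elements, sample a linear extension within TV distance $\varepsilon$ of uniform, and estimate $e(\prec)$ within a factor $1\pm\varepsilon$.*
- *Given a polytope of description length $n$ with two variables per inequality, together with concentric inner and outer balls whose radii have ratio $n^{O(1)}$, sample a point within TV distance $\varepsilon$ of uniform, and estimate the volume within a factor $1\pm\varepsilon$.*

The formal statements are Theorems 8 and 9.

Earlier samplers for linear extensions run a Markov chain for polynomially many steps. Bubley and Dyer [BD99] use $O(n^3\log(n/\varepsilon))$ steps, Huber [Hub06] gives an exact sampler, and a recent algorithm of Wang [Wan26] uses $O(n^2\log(n/\varepsilon))$ operations. Counting reduces to sampling in low depth (see [HKLYZ26]), so the sampler is the obstacle. We know of no earlier algorithm of depth $n^{o(1)}$ for either problem.

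The closest parallel result is that of Anari, Chewi and Vuong [ACV24]. They sample a smooth strongly log-concave density on $\mathbb R^d$ with condition number $\kappa$ in $\widetilde O(\kappa\log^2(d/\varepsilon))$ rounds. The logarithmic factor was improved in [ZS25], and lower bounds in the oracle model appear in [Dog26]. For densities whose interactions involve two coordinates at a time, we go beyond these algorithms in two ways.

- Our depth is polylogarithmic in $\kappa$. Only the number of processors is polynomial in $\kappa$.
- As a result we can handle hard constraints. Replacing the walls of a polytope by a smooth penalty makes $\kappa$ polynomially large, which we can afford.

### 1.1 Algorithm

Let $\mu_V\propto\exp(-V)$ be a density on $\mathbb R^d$, where $V$ is $1$-strongly convex and $\kappa$-smooth. The method of [ACV24] starts by drawing the Brownian motion that drives the Langevin diffusion. The trajectory is then the fixed point of a map that can be evaluated at all times simultaneously, and Picard iteration finds it. The iteration is applied on time windows of length about $1/\kappa$, which is where the factor $\kappa$ in the depth comes from.

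Our sampler also solves for a fixed point, but of a different equation. For an integer $k\ge2$, set

$$N=k^5,\qquad \tau=k^{-8},\qquad c=\sqrt{4\pi\tau},\qquad \mathbb T=(\mathbb Z/N\mathbb Z)^2. \tag{1}$$

Let $L$ be the graph Laplacian of the torus, so that $(L\phi)(z)=\sum_{z'\sim z}(\phi(z)-\phi(z'))$. Draw independent standard Gaussians $\xi(z)\in\mathbb R^d$ for $z\in\mathbb T$. Our "trajectory" is the field $\phi:\mathbb T\to\mathbb R^d$ that solves

$$(L\phi)(z)+\tau\nabla V(\phi(z))=c\,\xi(z)\qquad\text{for all }z\in\mathbb T. \tag{2}$$

Equivalently, $\phi$ is the fixed point of the Picard map

$$\phi\mapsto(L+\tau\kappa)^{-1}\bigl(c\xi+\tau(\kappa\phi-\nabla V(\phi))\bigr).$$

This map contracts by a factor $1-1/\kappa$, so iterating it would again take about $\kappa$ rounds. However, $L$ is symmetric, unlike a time derivative. The fixed point is therefore also the unique minimizer of the convex energy

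$$\mathcal E(\phi)=\frac12\sum_{z\in\mathbb T}\sum_{j=1}^2\|\phi(z+e_j)-\phi(z)\|^2+\tau\sum_{z\in\mathbb T}V(\phi(z))-c\sum_{z\in\mathbb T}\langle\xi(z),\phi(z)\rangle. \tag{3}$$

The first sum in (3) consists of convex functions of differences of two scalar variables. So if every term of $V$ is a convex function of a linear form in two coordinates, then the same is true of $\mathcal E$. Such an energy can be minimized by one minimum cut. We need only inverse polynomial accuracy, so the capacities are polynomially bounded integers, and the cut can be found in RNC.

> **Algorithm 1: Sampling by one minimum cut**
>
> **Input:** a pair potential $V$ (Definition 5), its smoothness bound $\kappa$, and an accuracy $\varepsilon$.
>
> 1. Set $\Gamma=\lceil C_0\kappa d/\varepsilon\rceil$, $\sigma=1/\Gamma$ and $k=\Gamma^6$, where $C_0$ is a universal constant.
> 2. In parallel, draw independent standard Gaussians $\zeta$ and $\xi(z)$, $z\in\mathbb T$, in $\mathbb R^d$.
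> 3. In parallel, compute the capacities of the network of Lemma 6 for the energy (3).
> 4. Find a minimum cut, and read off an approximate minimizer $\hat\phi$.
> 5. **Return** $\hat\phi(0)+\sigma\zeta$.

### 1.2 Analysis techniques

Parisi and Sourlas [PS79] discovered that in the continuum analogue of (2), the value $\phi(0)$ has law exactly $\mu_V$. This is called dimensional reduction. Klein, Landau and Perez [KLP84] gave a rigorous treatment of its supersymmetric formulation, and Albeverio, De Vecchi and Gubinelli [ADG20] proved the statement itself for convex potentials. The principle is theirs. We need it on a finite torus of polynomial size with a TV error bound, and we prove that version directly.

Here is a sketch for $d=1$ in the continuum, where the equation is $-\Delta\phi+V'(\phi)=\sqrt{4\pi}\,\xi$. Let $G=(-\Delta+V''(\phi))^{-1}$. For a test function $f$, put

$$C(y)=\mathbb E[f(\phi(0))\,\phi(y)],\qquad \rho(y)=\mathbb E[f'(\phi(0))\,G(y,0)].$$

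Apply Gaussian integration by parts to the equation and to its spatial derivative. This gives

$$-\Delta C(y)+\mathbb E[f(\phi(0))\,V'(\phi(y))]=4\pi\rho(y),\qquad \nabla C(y)=-2\pi y\,\rho(y).$$

Substitute the second identity into the first. Because the base space has dimension two, the multiples of $\rho$ cancel, and we are left with

$$\mathbb E[f(\phi(0))\,V'(\phi(y))]=-2\pi\langle y,\nabla\rho(y)\rangle.$$

Near the origin, $G(y,0)$ behaves like $-\frac1{2\pi}\log|y|$. Letting $y\to0$ gives $\mathbb E[fV']=\mathbb E[f']$ at $\phi(0)$, which characterizes $\mu_V$.

On the torus these identities hold up to small errors. We average them over a disc that is large compared with the lattice spacing and small compared with the correlation length $\tau^{-1/2}$. This bounds the relative Fisher information of $\phi(0)+\sigma\zeta$. As in [ACV24], the log-Sobolev inequality then yields a KL guarantee and hence a TV guarantee.

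The remaining ingredients are standard. Minimum cuts minimize pairwise submodular energies [PR75, Ish03, SF06], and doubling the variables removes the restriction on signs [HMNT93]. We compute volumes by annealing [DFK91, CV18]. Minimizing a randomly perturbed energy by a cut has also been used for approximate sampling under the name perturb-and-MAP [PY11]. What is new is the observation that the two-dimensional coupling stays within the class of energies that a cut can minimize, and the RNC algorithms that follow.

**Remark 2.** The exponent in the number of processors is large, and we have not optimized it. The number of processors also depends polynomially on $1/\varepsilon$ and on the aspect ratio. We make no claim about polytopes with three variables per inequality.

### 1.3 Applications

Linear extensions correspond to the simplices of the order polytope [Sta86], whose inequalities are $0\le x_i\le1$ and $x_i\le x_j$ for $i\prec j$. Our main application follows from this. By averaging independent samples, we also obtain RNC estimates of the probability that $i$ precedes $j$ and of the average height of an element, with inverse polynomial additive error. Computing either quantity exactly is #P-complete [BW91].

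The result for polytopes also covers the fractional independent set polytope

$$\{x\in[0,1]^n: x_u+x_v\le1\text{ for every edge }uv\}$$

of an arbitrary graph, and the polytope of $1$-Lipschitz functions on a connected graph that vanish at a fixed vertex. The first contains the ball of radius $1/5$ around $(1/3,\dots,1/3)$. The second contains the ball of radius $1/2$ around the origin. Both have polynomial diameter.

## 2 Preliminaries

We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix. For matrices, $\langle A,A'\rangle=\sum_{a,b}A_{ab}A'_{ab}$. For a random vector, $\|Y\|_{L^p}=(\mathbb E\|Y\|^p)^{1/p}$. The symbol $\lesssim$ hides universal constants only.

### 2.1 Log-concave distributions

A differentiable function $V$ is *$1$-strongly convex* if $V-\frac12\|\cdot\|^2$ is convex, and *$\kappa$-smooth* if $\nabla V$ is $\kappa$-Lipschitz. The relative Fisher information of a density $p$ is

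$$\mathrm{FI}(p\,\|\,\mu_V)=\mathbb E_p\|\nabla\log p+\nabla V\|^2.$$

If $V$ is smooth and $1$-strongly convex, then $\mu_V$ satisfies the log-Sobolev inequality $\mathrm{KL}\le\frac12\mathrm{FI}$ [BE85]. Together with Pinsker's inequality, this gives

$$d_{\rm TV}(p,\mu_V)\le\tfrac12\sqrt{\mathrm{FI}(p\,\|\,\mu_V)}. \tag{4}$$

Pinsker's inequality also gives

$$d_{\rm TV}\bigl(\mathcal N(x,\sigma^2I),\mathcal N(x',\sigma^2I)\bigr)\le\frac{\|x-x'\|}{2\sigma}. \tag{5}$$

### 2.2 Parallel computation

Processors perform bit operations and have access to fair random bits. Arithmetic on rationals, iterated sums and products, sorting, and transitive closure all take time $O(\log^2 Q)$ on $Q^{O(1)}$ processors for inputs of length $Q$.

A standard Gaussian can be generated to within $\delta$, except with probability $\delta$, in time $O(\log^2(1/\delta))$ on $\delta^{-O(1)}$ processors. To do so, tabulate its distribution function in parallel and invert the table. When an algorithm outputs a continuous random vector, the TV guarantee refers to the exact vector. The algorithm returns that vector to any prescribed inverse polynomial precision, except with inverse polynomial probability.

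We use one external algorithm.

**Fact 3** ([KUW86, MVV87]). *Suppose that a directed graph has nonnegative integer capacities, and that its size and total capacity are at most $U$. Then a minimum $s$–$t$ cut can be found with probability at least $1-\eta$ in time $O(\log^2(U/\eta))$ on $(U/\eta)^{O(1)}$ processors.*

Indeed, [KUW86] reduces maximum flow with such capacities to bipartite matching, and [MVV87] solves the latter in $\mathrm{RNC}^2$. The cut is the set of vertices reachable from $s$ in the residual graph.

## 3 Parallel sampling guarantees

We first state the guarantee for the exact fixed point, and then the guarantee for computing it.

### 3.1 The fixed point on the torus

The following is a finite, quantitative form of the dimensional reduction of [PS79, ADG20].

**Theorem 4.** *There is a universal constant $C_0$ for which the following holds. Let $V$ be $1$-strongly convex and $\kappa$-smooth, and let $\varepsilon\in(0,1)$. Set*

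$$\Gamma=\lceil C_0\kappa d/\varepsilon\rceil,\qquad\sigma=1/\Gamma,\qquad k=\Gamma^6.$$

*Let $\phi$ solve (2), and let $\zeta\sim\mathcal N(0,I)$ be independent of $\xi$. Then*

$$d_{\rm TV}\bigl(\operatorname{law}(\phi(0)+\sigma\zeta),\,\mu_V\bigr)\le\varepsilon/4.$$

The proof is in §A.

### 3.2 Computing the fixed point

**Definition 5 (Pair potential).** A *pair potential* with $m\ge1$ terms and bound $B\ge1$ is a function

$$V(x)=\frac12\|x\|^2+\sum_{t=1}^m\psi_t(\langle a_t,x\rangle)$$

with the following properties. Each $a_t\in\mathbb R^d$ has norm at most $1$ and at most two nonzero entries. Each $\psi_t$ is convex, with $\psi_t(0)=0$ and $|\psi_t'(0)|\le B$, and $\psi_t'$ is $B$-Lipschitz.

A pair potential is $1$-strongly convex and $\kappa$-smooth with $\kappa=1+mB$.

**Lemma 6.** *Let $\mathcal F(x)=\sum_{t=1}^{m'}g_t(\langle a_t,x\rangle)$ on $\mathbb R^{n'}$, where $n'\ge2$, each $g_t$ is convex, and each $a_t$ has at most two nonzero entries. Let $\mathcal G=\{-K\delta,\dots,(K-1)\delta,K\delta\}$, and suppose that each term has absolute value at most $B'$ on $\mathcal G^{n'}$.*

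*For every $\eta\in(0,1)$ there is a network, of size and total integer capacity polynomial in $n',m',K,B',1/\eta$, such that every minimum cut determines a point $\hat x$ with*

$$\mathcal F(\hat x)\le\min_{\mathcal G^{n'}}\mathcal F+\eta.$$

*Each capacity is computed from the signs of the entries of one $a_t$ and a constant number of inverse polynomially accurate evaluations of the corresponding term, or is the sum of such capacities plus one.*

**Theorem 7.** *Let $V$ be a pair potential with $m$ terms and bound $B$. Let $\varepsilon\in(0,1/2]$ and $Q=dmB/\varepsilon$. Assume that the signs of the entries of the $a_t$ are known. Assume also that each term can be evaluated to any accuracy $Q^{-O(1)}$, at points with $O(\log Q)$-bit coordinates, in time $O(\log^2Q)$ on $Q^{O(1)}$ processors.*

*Then Algorithm 1 runs in time $O(\log^2Q)$ on $Q^{O(1)}$ processors, and the law of its output is within TV distance $\varepsilon$ of $\mu_V$.*

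Both proofs are in §B.

## 4 Implications for polytopes and linear extensions

**Theorem 8.** *Let $P=\{x\in\mathbb R^d:\langle a_t,x\rangle\le b_t,\ t\in[m]\}$, where each $a_t$ has at most two nonzero entries. Suppose that we are given $x_0,r,R$ such that $P$ contains the ball of radius $r$ around $x_0$ and lies in the ball of radius $R$ around $x_0$. Let all data be rational, with total length $\Lambda$. Let $\varepsilon\in(0,1/2]$ and $Q=\Lambda R/(r\varepsilon)$.*

*In time $O(\log^2Q)$ on $Q^{O(1)}$ processors we can*

1. *sample a point whose law is within TV distance $\varepsilon$ of the uniform distribution on $P$;*
2. *output a number that lies in $(1\pm\varepsilon)\operatorname{vol}(P)$ with probability at least $1-\varepsilon$.*

**Theorem 9.** *Let $\prec$ be a partial order on $[n]$, and let $\varepsilon\in(0,1/2]$. In time $O(\log^2(n/\varepsilon))$ on $(n/\varepsilon)^{O(1)}$ processors we can*

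1. *output a linear extension whose law is within TV distance $\varepsilon$ of uniform;*
2. *output a number that lies in $(1\pm\varepsilon)\,e(\prec)$ with probability at least $1-\varepsilon$.*

To prove Theorem 8, we replace the constraints by a quadratic penalty and apply Theorem 7. For the volume, all stages of the annealing run at the same time. Theorem 9 is the case of the order polytope. The details are in §C.

## A Proofs for the fixed point

Until the last proof of this section, we assume that $V$ is infinitely differentiable, with bounded derivatives of every order at least two. We also assume that

$$I\preceq\nabla^2V\preceq\kappa I,\qquad \|\nabla^2V(x)-\nabla^2V(x')\|\le\gamma\|x-x'\|.$$

The parameters are those of (1), with any $k\ge2$ and $\sigma\in(0,1]$.

We represent the coordinates of $z\in\mathbb T$ by integers in $(-N/2,N/2]$. Norms of fields are Euclidean norms on $(\mathbb R^d)^{\mathbb T}$. Let $H$ be the block diagonal operator with blocks $H(z)=\nabla^2V(\phi(z))$, and let

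$$G=(L+\tau H)^{-1},$$

with $d\times d$ blocks $G(y,z)$. The operator $G$ is symmetric. We write $\delta_z$ for the indicator function of $z$.

Since $\mathcal E$ is strongly convex, (2) has a unique solution. By the inverse function theorem, $\phi$ is a smooth function of $\xi$, with

$$\partial\phi/\partial\xi=c\,G. \tag{6}$$

The first and second derivatives of $\phi$ in $\xi$ are bounded, which justifies the Gaussian integrations by parts below. By uniqueness, the law of $\phi$ is invariant under translations of $\mathbb T$.

We first bound $G$. The *$j$-th seam* is the set $\{z:|z_j|\ge N/2-1\}$.

**Lemma 10.** *For every $\phi$, every unit vector $v\in\mathbb R^d$, every $z\in\mathbb T$ and $j\in\{1,2\}$:*

1. $\|G\|\le1/\tau$.
2. $\|G(\delta_0v)\|\lesssim\kappa\sqrt{(\log k)/\tau}$ *and* $\|G((\delta_{z+e_j}-\delta_z)v)\|\lesssim\kappa\sqrt{\log k}$.
3. *The restriction of $G(\delta_0v)$ to the $j$-th seam has norm $\lesssim\tau^{-1}e^{-k/4}$.*

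*Proof.* Item 1 follows from $L+\tau H\succeq\tau I$.

For item 2, let $G_0=(L+\tau)^{-1}$. Then $G=(I-\tau G(H-I))\,G_0$, so $\|Gu\|\le\kappa\|G_0u\|$ for every field $u$. The eigenvalues of $L$ are

$$\lambda_p=\sum_{j=1}^24\sin^2(\pi p_j/N)\ge16\|p\|^2/N^2,\qquad p\in\mathbb T.$$

Since $N^2\tau=k^2$, we have

$$A:=\frac1{N^2}\sum_p\frac1{\lambda_p+\tau}\le\frac1{k^2}+\sum_{p\ne0}\frac1{16\|p\|^2}\lesssim\log k.$$

By Parseval's identity,

$$\|G_0\delta_0\|^2=\frac1{N^2}\sum_p\frac1{(\lambda_p+\tau)^2}\le\frac A\tau,\qquad \|G_0(\delta_{z+e_j}-\delta_z)\|^2\le\frac1{N^2}\sum_p\frac{\lambda_p}{(\lambda_p+\tau)^2}\le A.$$

For item 3 we use the argument of Combes and Thomas [CT73]. Let $h(z)=\frac{\sqrt\tau}2|z_j|$. This function changes by at most $\sqrt\tau/2$ across an edge in direction $j$, and does not change across other edges. Hence, for every field $u$,

$$\langle u,e^{h}(L+\tau H)e^{-h}u\rangle\ge\langle u,(L+\tau H)u\rangle-2\bigl(\cosh(\sqrt\tau/2)-1\bigr)\|u\|^2\ge\frac\tau2\|u\|^2.$$

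It follows that $\|e^hGe^{-h}\|\le2/\tau$, and so $\|e^hG(\delta_0v)\|\le2/\tau$. On the seam, $h\ge k/4-1$, because $N\sqrt\tau=k$. ∎

Next we show that $\phi$ varies slowly. Put

$$\omega=\kappa\sqrt{d\,\tau\log k}.$$

**Lemma 11.** *For all $z$ and $j$, we have $\|\phi(z+e_j)-\phi(z)\|_{L^4}\lesssim\omega$. Consequently $\|\phi(y)-\phi(0)\|_{L^2}\lesssim\|y\|\,\omega$ for all $y$.*

*Proof.* Let $Y=\phi(z+e_j)-\phi(z)$. By translation invariance, $\mathbb EY=0$. By (6) and Lemma 10(2), each coordinate $Y_a$ is an $O(\kappa\sqrt{\tau\log k})$-Lipschitz function of $\xi$. Gaussian concentration gives $\|Y_a\|_{L^4}\lesssim\kappa\sqrt{\tau\log k}$, and $\|Y\|_{L^4}^2\le\sum_a\|Y_a\|_{L^4}^2$. For the second claim, sum along a lattice path from $0$ to $y$. ∎

We now derive the lattice versions of the two identities in §1.2. Let

$$(D_ju)(z)=\tfrac12\bigl(u(z+e_j)-u(z-e_j)\bigr).$$

The operator $D_j$ is antisymmetric and commutes with $L$. It obeys the chain rule up to the error

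$$\beta_j=D_j(\nabla V\circ\phi)-HD_j\phi.$$

Taylor's theorem gives $\|\beta_j(z)\|\le\frac\gamma4\sum_\pm\|\phi(z\pm e_j)-\phi(z)\|^2$. Summing over the $N^2$ sites and using Lemma 11,

$$\|\beta_j\|_{L^2}\lesssim N\gamma\,\omega^2. \tag{7}$$

Let $Z_j$ denote multiplication by the coordinate $z_j$. A direct computation gives

$$LZ_j-Z_jL=-2D_j+S_j. \tag{8}$$

Here $S_j$ has entries $\pm N$ on the edges where $z_j$ wraps around, and is zero elsewhere. Thus $\|S_j\|=N$, and $S_ju$ depends only on the restriction of $u$ to the $j$-th seam.

Let $X=\phi(0)+\sigma\zeta$, and fix a smooth compactly supported $f:\mathbb R^d\to\mathbb R^d$. Write $F=f(X)$, and let $J$ be the matrix with entries $J_{ab}=\partial_bf_a(X)$. Define

$$C(y)=\mathbb E\langle F,\phi(y)\rangle,\qquad\rho(y)=\mathbb E\langle J,G(y,0)\rangle.$$

**Lemma 12.** *For all $y\in\mathbb T$ and $j\in\{1,2\}$,*

$$(LC)(y)+\tau\,\mathbb E\langle F,\nabla V(\phi(y))\rangle=c^2\rho(y), \tag{9}$$

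$$(D_jC)(y)=-\frac{c^2}2\,y_j\,\rho(y)+\frac{c^2}2\,\mathbb E\langle J,(GS_jG)(y,0)\rangle-\tau\,\mathbb E\langle F,(G\beta_j)(y)\rangle. \tag{10}$$

*Proof.* Let $i$ and $i'$ range over $\mathbb T\times[d]$. By (6) and the symmetry of $G$,

$$\frac{\partial F_a}{\partial\xi_i}=c\sum_bJ_{ab}\,G_{i,(0,b)}.$$

Gaussian integration by parts gives $\mathbb E\langle F,\xi(y)\rangle=c\rho(y)$. Pairing (2) with $F$ now proves (9).

For (10), apply $D_j$ to (2). This gives $(L+\tau H)D_j\phi=cD_j\xi-\tau\beta_j$, and hence

$$D_j\phi=c\,GD_j\xi-\tau\,G\beta_j. \tag{11}$$

By (6), the $(y,a)$ entry of $cGD_j\xi$ is $\sum_{i,i'}\frac{\partial\phi_a(y)}{\partial\xi_i}(D_j)_{ii'}\,\xi_{i'}$. Integrating by parts in $\xi_{i'}$,

$$\mathbb E\langle F,(cGD_j\xi)(y)\rangle=\sum_{a,i,i'}(D_j)_{ii'}\,\mathbb E\Bigl[\frac{\partial\phi_a(y)}{\partial\xi_i}\frac{\partial F_a}{\partial\xi_{i'}}+F_a\frac{\partial^2\phi_a(y)}{\partial\xi_i\,\partial\xi_{i'}}\Bigr].$$

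The second derivatives are symmetric in $(i,i')$ and $D_j$ is antisymmetric, so their contribution vanishes. What remains is $c^2\,\mathbb E\langle J,(GD_jG)(y,0)\rangle$.

Since $H$ commutes with $Z_j$, identity (8) gives

$$Z_jG-GZ_j=G(LZ_j-Z_jL)G=-2GD_jG+GS_jG.$$

The $(y,0)$ block of the left side is $y_jG(y,0)$. Therefore

$$(GD_jG)(y,0)=-\tfrac12y_jG(y,0)+\tfrac12(GS_jG)(y,0).$$

Pairing (11) with $F$ proves (10). ∎

**Proposition 13.** *The law $p$ of $X=\phi(0)+\sigma\zeta$ satisfies*

$$\sqrt{\mathrm{FI}(p\,\|\,\mu_V)}\lesssim\kappa\sigma\sqrt d+\Bigl(\gamma\kappa^2d+\frac{\kappa^2\sqrt d}\sigma\Bigr)\frac{\log k}k.$$

*Proof.* **The weights.** Let $\ell=k^3$. On $\mathbb R^2$, define

$$w(y)=\Bigl(1-\frac{\|y\|^2}{\ell^2}\Bigr)_+^5,\qquad q(y)=\frac{\ell^2}{24}\Bigl(1-\frac{\|y\|^2}{\ell^2}\Bigr)_+^6.$$

Then $\nabla q=-\frac12yw$, and so $-\Delta q=w+\frac12\langle y,\nabla w\rangle$. Also $\int w=\pi\ell^2/6=4\pi q(0)$.

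Since $\ell+2<N/2-1$, we may regard $w$ and $q$ as functions on $\mathbb T$. Define

$$r_1=Lw+\sum_jD_j^2w,\qquad r_2=w+\frac12\sum_jy_jD_jw-Lq,\qquad\Omega=\sum_yw(y).$$

Both $w$ and $q/\ell^2$ are $C^4$, and their derivatives of order $i\le4$ are $O(\ell^{-i})$. Taylor's theorem therefore gives

$$|r_1|\lesssim\ell^{-4},\qquad|r_2|\lesssim\ell^{-2},\qquad|D_jw|\lesssim\ell^{-1}.$$

These three functions vanish for $\|y\|>\ell+2$, and $\sum_yr_1(y)=0$. As vectors indexed by $\mathbb T$, they and $q$ satisfy

$$\|r_1\|_1\lesssim\ell^{-2},\qquad\|r_2\|\lesssim\ell^{-1},\qquad\|D_jw\|\lesssim1,\qquad\|q\|\lesssim\ell^3. \tag{12}$$

Comparing the sum with the integral, $\Omega\gtrsim\ell^2$ and $|4\pi q(0)/\Omega-1|\lesssim1/\ell$.

**Averaging the identities.** Since $L$ is symmetric and $D_j$ is antisymmetric,

$$\sum_yw\,LC=\sum_yr_1C+\sum_{j,y}(D_jw)(D_jC).$$

Multiply (9) by $w(y)$, sum over $y$, and substitute (10). We obtain

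$$\begin{aligned}\tau\sum_yw(y)\,\mathbb E\langle F,\nabla V(\phi(y))\rangle={}&c^2\sum_y(Lq+r_2)\,\rho-\sum_yr_1C+\tau\sum_{j,y}D_jw(y)\,\mathbb E\langle F,(G\beta_j)(y)\rangle\\&-\frac{c^2}2\sum_{j,y}D_jw(y)\,\mathbb E\langle J,(GS_jG)(y,0)\rangle.\end{aligned}$$

From $(L+\tau H)G=I$ we have

$$\sum_y(Lq)(y)\,G(y,0)=q(0)I-\tau\sum_yq(y)H(y)G(y,0).$$

Divide the previous identity by $\tau\Omega$, and use $c^2=4\pi\tau$ and $\sum_yr_1=0$. The result is

$$\mathbb E\langle F,\nabla V(X)\rangle-\mathbb E\operatorname{tr}J=\mathbb E\langle F,U_1+U_2+U_3\rangle+\mathbb E\langle J,M_1+M_2+M_3\rangle, \tag{13}$$

where

$$\begin{aligned}U_1&=\frac1\Omega\sum_yw(y)\bigl(\nabla V(X)-\nabla V(\phi(y))\bigr),&M_1&=\Bigl(\frac{4\pi q(0)}\Omega-1\Bigr)I,\\U_2&=-\frac1{\tau\Omega}\sum_yr_1(y)\bigl(\phi(y)-\phi(0)\bigr),&M_2&=\frac{4\pi}\Omega\sum_y\bigl(r_2(y)I-\tau q(y)H(y)\bigr)G(y,0),\\U_3&=\frac1\Omega\sum_{j,y}D_jw(y)\,(G\beta_j)(y),&M_3&=-\frac{2\pi}\Omega\sum_{j,y}D_jw(y)\,(GS_jG)(y,0).\end{aligned}$$

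None of these six quantities depends on $f$.

**Bounding the errors.** Recall that $N=k^5$, $\tau=k^{-8}$ and $\ell=k^3$. By Lemma 11 and (12),

$$\|U_1\|_{L^2}\lesssim\kappa(\sigma\sqrt d+\ell\omega)=\kappa\sigma\sqrt d+\frac{\kappa^2\sqrt{d\log k}}k,\qquad\|U_2\|_{L^2}\lesssim\frac\omega{\tau\ell^3}=\frac{\kappa\sqrt{d\log k}}{k^5}.$$

By Cauchy–Schwarz, Lemma 10(1), (7) and (12),

$$\|U_3\|_{L^2}\lesssim\frac{N\gamma\omega^2}{\tau\ell^2}=\frac{\gamma\kappa^2d\log k}k.$$

The matrices can be bounded for every $\xi$. We have $\|M_1\|\lesssim k^{-3}$. Applying the other two to a unit vector, and using Cauchy–Schwarz, Lemma 10 and (12),

$$\|M_2\|\lesssim\frac{\ell^{-1}+\tau\kappa\ell^3}{\ell^2}\cdot\kappa\sqrt{\frac{\log k}\tau}\lesssim\frac{\kappa^2\sqrt{\log k}}k,\qquad\|M_3\|\lesssim\frac{Ne^{-k/4}}{\ell^2\tau^2}=k^{15}e^{-k/4}\lesssim\frac1k.$$

**Conclusion.** The matrix $M=M_1+M_2+M_3$ is a function of $\xi$ alone. Integration by parts in $\zeta$ therefore gives $\mathbb E\langle J,M\rangle=\mathbb E\langle F,M\zeta\rangle/\sigma$. The density $p$ is smooth and positive, so $-\mathbb E\operatorname{tr}J=\mathbb E\langle F,\nabla\log p(X)\rangle$. With $\Xi=U_1+U_2+U_3+M\zeta/\sigma$, identity (13) becomes

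$$\mathbb E\langle f(X),\nabla V(X)+\nabla\log p(X)\rangle=\mathbb E\langle f(X),\Xi\rangle.$$

As $f$ is arbitrary, $\nabla V(X)+\nabla\log p(X)=\mathbb E[\Xi\mid X]$. Hence $\mathrm{FI}(p\,\|\,\mu_V)\le\|\Xi\|_{L^2}^2$. The claim follows from the bounds above, together with $\|M\zeta\|_{L^2}\le\sqrt d\,\sup_\xi\|M\|$ and $\sigma\le1$. ∎

*Proof of Theorem 4.* We now drop the extra regularity assumptions on $V$. Let $s=\Gamma^{-2}$, and define $V_s(x)=\mathbb E\,V(x+sY)$ with $Y\sim\mathcal N(0,I)$. This function is used only in the analysis.

The Hessian of $V_s$ is the Gaussian average of the almost everywhere defined Hessian of $V$. So $V_s$ satisfies the assumptions of this section, and (5) shows that we may take $\gamma=\kappa/s$. Moreover,

$$0\le V_s-V\le\kappa s^2d/2,\qquad\|\nabla V_s-\nabla V\|\le\kappa s\sqrt d.$$

The first bound gives $d_{\rm TV}(\mu_{V_s},\mu_V)\le\kappa s^2d/2\le\varepsilon/C_0$.

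Let $\phi^s$ solve (2) for $V_s$, with the same $\xi$. The energy for $V_s$ is $\tau$-strongly convex, and its gradient at $\phi$ has norm at most $\tau N\kappa s\sqrt d$. Hence $\|\phi-\phi^s\|\le N\kappa s\sqrt d$. By translation invariance,

$$\mathbb E\|\phi(0)-\phi^s(0)\|^2=N^{-2}\,\mathbb E\|\phi-\phi^s\|^2\le\kappa^2s^2d.$$

Apply (5) conditionally on $\xi$. The laws of $\phi(0)+\sigma\zeta$ and $\phi^s(0)+\sigma\zeta$ are then within TV distance $\kappa s\sqrt d/(2\sigma)\le\varepsilon/C_0$.

Finally, apply Proposition 13 to $V_s$. We have $\kappa\le\Gamma$ and $(\log k)/k\le6k^{-5/6}=6\Gamma^{-5}$. By (4), the TV distance between $\operatorname{law}(\phi^s(0)+\sigma\zeta)$ and $\mu_{V_s}$ is

$$\lesssim\frac{\kappa\sqrt d}\Gamma+\frac{\kappa^3d\,\Gamma^2+\kappa^2\sqrt d\,\Gamma}{\Gamma^5}\lesssim\frac{\kappa d}\Gamma\le\frac\varepsilon{C_0}.$$

The three errors add up to at most $\varepsilon/4$ when $C_0$ is large enough. ∎

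## B Proofs for the minimum cut

*Proof of Lemma 6.* **Fixing the signs.** Write $\langle a_t,x\rangle=ax_i+a'x_{i'}$ with $i\ne i'$, allowing zero coefficients. Introduce variables $u,v\in\mathcal G^{n'}$, and replace the $t$-th term by

$$\begin{cases}\frac12g_t(au_i+a'u_{i'})+\frac12g_t(-av_i-a'v_{i'})&\text{if }aa'\le0,\\[2pt]\frac12g_t(au_i-a'v_{i'})+\frac12g_t(-av_i+a'u_{i'})&\text{if }aa'>0.\end{cases}$$

Call the resulting sum $\widehat{\mathcal F}(u,v)$. In both cases the two arguments of $g_t$ average to $\langle a_t,(u-v)/2\rangle$. By convexity,

$$\mathcal F\bigl((u-v)/2\bigr)\le\widehat{\mathcal F}(u,v),\qquad\widehat{\mathcal F}(x,-x)=\mathcal F(x).$$

So it suffices to minimize $\widehat{\mathcal F}$ on the grid to within $\eta$, and to return $\hat x=(u-v)/2$.

Each summand of $\widehat{\mathcal F}$ has the form $h(y,y')=\frac12g_t(\alpha y+\alpha'y')$, where $y,y'$ are two distinct variables and $\alpha\alpha'\le0$. It is bounded by $B'$ on the grid. Since $g_t$ is convex and $\alpha\alpha'\le0$,

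$$h(y+\delta,y'+\delta)-h(y+\delta,y')-h(y,y'+\delta)+h(y,y')\le0. \tag{14}$$

**The network.** For each of the $2n'$ variables $y$ and each $l\in\{1,\dots,2K\}$, create a node $(y,l)$. Let $I_{y,l}$ be the indicator of $y\ge(l-K)\delta$. We place $(y,l)$ on the source side when $I_{y,l}=1$. Add arcs of infinite capacity from $(y,l+1)$ to $(y,l)$. Finite cuts then correspond exactly to grid points.

Telescoping in both arguments writes $h(y,y')$ as the sum of a constant, linear terms in the indicators, and

$$\sum_{l,l'}\Delta_{ll'}\,I_{y,l}\,I_{y',l'}.$$

Each $\Delta_{ll'}$ is a second difference as in (14), so it is nonpositive. Rewrite each product using

$$\Delta\,II'=|\Delta|\,I(1-I')-|\Delta|\,I.$$

The term $|\Delta_{ll'}|\,I_{y,l}(1-I_{y',l'})$ is represented by an arc from $(y,l)$ to $(y',l')$ of capacity $|\Delta_{ll'}|$. A linear term $\nu I_{y,l}$ is represented by an arc of capacity $|\nu|$. This arc goes from $(y,l)$ to the sink if $\nu>0$, and from the source to $(y,l)$ if $\nu<0$. Up to an additive constant, the capacity of a finite cut equals $\widehat{\mathcal F}$ at the corresponding grid point.

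**Rounding.** There are $A=O(m'K^2)$ finite arcs, each of capacity $O(B')$. Let $\eta'=\eta/(2A)$. Replace the coefficient of each finite arc by an integer multiple of $\eta'$ at distance at most $\eta'$, keeping the coefficients $|\Delta_{ll'}|$ nonnegative. This requires only approximate evaluations of the terms.

Every finite cut changes by at most $\eta/2$, up to a common constant. So a minimum cut of the rounded network is within $\eta$ of optimal. Measure the capacities in units of $\eta'$, and replace each infinite capacity by one plus the sum of the finite ones. ∎

*Proof of Theorem 7.* All the parameters $\Gamma,k,N,1/\tau,1/\sigma$ are $Q^{O(1)}$. The energy (3) is a function of $n'=dN^2$ scalar variables. Its terms are

$$\tfrac12\bigl(\phi_a(z+e_j)-\phi_a(z)\bigr)^2,\qquad\tfrac\tau2\phi_a(z)^2-c\,\xi_a(z)\phi_a(z),\qquad\tau\,\psi_t(\langle a_t,\phi(z)\rangle).$$

Each has the form required by Lemma 6. The energy is $\tau$-strongly convex. It is also $9$-smooth, because $\|L\|\le8$ and $\tau\kappa\le1$.

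By Markov's inequality, $\|\xi\|\le N\sqrt{8d/\varepsilon}$ except with probability $\varepsilon/8$. On this event,

$$\|\phi\|\le\frac{\|\nabla\mathcal E(0)\|}\tau\le NmB+\frac{cN\sqrt{8d/\varepsilon}}\tau=:R_0=Q^{O(1)}.$$

Choose $\eta=Q^{-O(1)}$ and a negative power of two $\delta=Q^{-O(1)}$ such that

$$\frac2\tau\Bigl(\frac98n'\delta^2+\eta\Bigr)\le\Bigl(\frac{\varepsilon\sigma}2\Bigr)^2.$$

Let $K=\lceil R_0/\delta\rceil$. Every term is bounded by $Q^{O(1)}$ on the grid, since $|\psi_t(u)|\le B(|u|+u^2/2)$.

The grid point nearest to $\phi$ has energy at most $\mathcal E(\phi)+\frac98n'\delta^2$, by smoothness. Lemma 6 and strong convexity then show that a minimum cut yields $\hat\phi$ with

$$\|\hat\phi-\phi\|\le\varepsilon\sigma/2.$$

The network has size and total capacity $Q^{O(1)}$. All its capacities are computed in parallel, and they use each coordinate of $\xi$ only to precision $Q^{-O(1)}$. By Fact 3, we find the cut in time $O(\log^2Q)$ on $Q^{O(1)}$ processors. We allow total failure probability $\varepsilon/8$ for generating the Gaussians and finding the cut.

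The vector $\zeta$ is independent of $(\phi,\hat\phi)$. By (5), the laws of $\hat\phi(0)+\sigma\zeta$ and $\phi(0)+\sigma\zeta$ are within TV distance $\varepsilon/8+\varepsilon/8+\varepsilon/4$. Theorem 4 completes the proof. ∎

## C Proofs for polytopes and linear extensions

In the setting of Theorem 8, translate and scale so that $x_0=0$ and $r=1$. Discard zero rows, and rescale each inequality by a power of two so that $1/2\le\|a_t\|\le1$. Since $P$ contains the unit ball, $b_t\ge1/2$.

We may assume that $1/\varepsilon$ is an integer and that $\varepsilon\le1/20$. It also suffices to prove the theorem with errors $O(\varepsilon)$. Let $\lambda=(4d/\varepsilon)^2$, and define

$$\Phi(x)=\frac\lambda2\sum_{t=1}^m\bigl(\langle a_t,x\rangle-b_t\bigr)_+^2,\qquad Z(\theta)=\int\exp\Bigl(-\frac{\|x\|^2}{2\theta^2}-\Phi(x)\Bigr)dx.$$

Let $\nu_\theta$ be the probability measure whose density is proportional to this integrand.

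**Lemma 14.**

1. *If $\theta\ge R/\varepsilon$, then $Z(\theta)\in(1\pm\varepsilon)\operatorname{vol}(P)$, and $\nu_\theta$ is within TV distance $2\varepsilon$ of the uniform distribution on $P$.*
2. *If $\theta=\varepsilon/d$, then $1-\varepsilon\le Z(\theta)/(2\pi\theta^2)^{d/2}\le1$.*
3. *If $\theta'=(1+1/d)\,\theta$, then $1/e\le Z(\theta)/Z(\theta')\le1$.*

*Proof.* Let $g(x)=\max_t\langle a_t,x\rangle/b_t$, so that $\{g\le1+u\}=(1+u)P$ for $u\ge0$. If $g(x)=1+u$, then some inequality is violated by at least $u/2$, and so $\Phi(x)\ge\lambda u^2/8$. Using $d\cdot u\le\lambda u^2/16+4d^2/\lambda$,

$$\frac1{\operatorname{vol}(P)}\int_{\mathbb R^d\setminus P}e^{-\Phi}\le\int_0^\infty d\,(1+u)^{d-1}e^{-\lambda u^2/8}\,\mathrm du\le2d\,e^{4d^2/\lambda}\sqrt{\pi/\lambda}=\frac{\sqrt\pi}2e^{\varepsilon^2/4}\varepsilon\le\varepsilon.$$

If $\theta\ge R/\varepsilon$, the integrand of $Z(\theta)$ lies in $[1-\varepsilon,1]$ on $P$. This proves the bound on $Z(\theta)$. It also shows that on $P$, the density of $\nu_\theta$ is at least $\frac{1-\varepsilon}{1+\varepsilon}$ times the uniform density. Item 1 follows.

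For item 2, note that $\Phi\ge0$ and that $\Phi$ vanishes on the unit ball. By Markov's inequality, $\mathcal N(0,\theta^2I)$ puts mass at most $d\theta^2\le\varepsilon$ outside that ball.

For item 3, the upper bound is immediate. Let $\alpha=\theta/\theta'<1$. Since $\Phi$ is convex and nonnegative with $\Phi(0)=0$, we have $\Phi(\alpha y)\le\Phi(y)$. The substitution $x=\alpha y$ gives $Z(\theta)\ge\alpha^dZ(\theta')\ge Z(\theta')/e$. ∎

*Proof of Theorem 8.* Let $\theta_i=(\varepsilon/d)(1+1/d)^i$, and let $T$ be the first index with $\theta_T\ge R/\varepsilon$. Then $T=O(d\log(dR/\varepsilon))$ and $\theta_T\le2R/\varepsilon$.

Under the substitution $x=\theta_iy$, the measure $\nu_{\theta_i}$ becomes $\mu_V$ for the pair potential

$$V(y)=\frac12\|y\|^2+\sum_{t=1}^m\frac\lambda2\bigl(\theta_i\langle a_t,y\rangle-b_t\bigr)_+^2.$$

We may take its bound to be $B=\max\{Q,\lambda\theta_T^2\}=Q^{O(1)}$. Its terms are evaluated by rational arithmetic on numbers of length $Q^{O(1)}$. By Theorem 7, we can sample each $\nu_{\theta_i}$ to any accuracy $Q^{-O(1)}$ in time $O(\log^2Q)$ on $Q^{O(1)}$ processors. Taking $i=T$ and applying Lemma 14(1) proves the first claim.

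For the volume, consider the ratios

$$p_i=\frac{Z(\theta_{i-1})}{Z(\theta_i)}=\mathbb E_{x\sim\nu_{\theta_i}}\exp\Bigl(-\frac12\bigl(\theta_{i-1}^{-2}-\theta_i^{-2}\bigr)\|x\|^2\Bigr),\qquad i=1,\dots,T.$$

The function being averaged takes values in $[0,1]$ and is $(1/\theta_0)$-Lipschitz. For all $i$ at once, draw $O((T/\varepsilon)^2\log(T/\varepsilon))$ independent samples from $\nu_{\theta_i}$, each with TV error at most $\varepsilon/T$. Evaluate the function on each sample with enough precision that rounding adds bias at most $\varepsilon/T$. Let $\hat p_i$ be the empirical mean.

By Hoeffding's inequality and a union bound, with probability at least $1-\varepsilon$ we have $|\hat p_i-p_i|\le3\varepsilon/T$ for every $i$. Since $p_i\ge1/e$ by Lemma 14(3), this implies

$$\prod_i\hat p_i=(1\pm O(\varepsilon))\prod_ip_i=(1\pm O(\varepsilon))\,\frac{Z(\theta_0)}{Z(\theta_T)}.$$

By Lemma 14(1) and (2), the number $(2\pi\theta_0^2)^{d/2}/\prod_i\hat p_i$ lies in $(1\pm O(\varepsilon))\operatorname{vol}(P)$. We compute it to relative accuracy $\varepsilon$ and undo the scaling. No sample depends on any other, so the total time is $O(\log^2Q)$. ∎

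*Proof of Theorem 9.* After computing a transitive closure, we may assume that the whole relation $\prec$ is given. Let

$$P=\{x\in[0,1]^n:x_i\le x_j\text{ whenever }i\prec j\}.$$

Up to a null set, $P$ is the disjoint union of one simplex of volume $1/n!$ for each linear extension [Sta86]. Hence $e(\prec)=n!\operatorname{vol}(P)$, and sorting the coordinates of a uniform point of $P$ gives a uniform linear extension.

Define $x_0$ by

$$(x_0)_j=\frac{1+|\{i:i\prec j\}|}{n+1}.$$

If $i\prec j$, then $j$ has more predecessors than $i$. So every inequality of $P$ holds at $x_0$ with slack at least $1/(n+1)$. Theorem 8 therefore applies with $r=1/(2(n+1))$ and $R=n$, and then $Q=(n/\varepsilon)^{O(1)}$. This proves the counting claim.

For sampling, apply Theorem 8 with accuracy $\varepsilon/4$. Compute the point to precision $\delta=\varepsilon/(8n^2)$, with failure probability at most $\varepsilon/4$, and sort its coordinates. The sorted coordinates of a uniform point of $P$ have the same law as those of a uniform point of $[0,1]^n$. So two of them lie within $2\delta$ of each other with probability at most $2n^2\delta=\varepsilon/4$. Outside this event, rounding does not change their order.

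If the resulting order is not a linear extension, output instead an order that sorts the coordinates of $x_0$, which is always one. The law of the output is within TV distance $\varepsilon$ of uniform. ∎
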